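# A cubic bound for the Darboux polynomials in integrating factors obtained from nonlocal symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nonlocal symmetry of a rational second order ordinary differential equation (rational 2ODE) determines a polynomial 1-form $\omega$, of some degree $d$. The linear methods for its integrating factor raise the degree of their candidates with no rule for stopping. We prove that, if $\omega$ has a Darboux integrating factor, then either $\omega$ comes from a Riccati equation by an algebraic substitution, or the product of all its irreducible Darboux polynomials has degree at most $C(d+2)^3$, with $C$ an absolute constant. The bound holds in any number of variables and does not involve the singularities. The exponent $3$ is optimal, and no bound in terms of $d$ exists in the Riccati case.

## 1 Introduction

The costly step in the search for Liouvillian first integrals is finding the Darboux polynomials (DPs) of the integrating factor. For rational 2ODEs, Deme, Duarte and da Mota [1] use a nonlocal symmetry to write linear equations for a product $\Upsilon$ of these DPs. Their procedure is a semi-algorithm, because the degree of $\Upsilon$ is unknown. Their Question 1 asks whether this degree can be bounded.

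The later study of these linear equations in the plane [2] proceeds degree by degree, and the algorithms of Chèze [3] and Chèze–Combot [4] take a degree bound as input. The bound $d+2$ for invariant curves needs hypotheses on the singularities [5, 6]. Without them, quadratic systems can have DPs of any degree and no rational first integral [7, 8].

The closest earlier work is that of Cousin, Lins Neto and Pereira [9]. For a plane foliation with a Liouvillian but no rational first integral, they find *one* invariant curve of degree at most $12(d-1)$. They also bound the degree of an integrating factor, but in terms of the reduction of singularities and the Camacho–Sad indices. The bounds in the recent decision procedure for rational first integrals [10] also depend on such local data.

Here we bound *all* the DPs in terms of the degree alone, apart from an exceptional class in which this is impossible. From [9] we take the cyclic cover, Lemma 3.3, and the idea of producing polynomials of small degree from logarithmic forms and from relations among their characters. The new step bounds the multiplicities of the zeros of the integrating factor, by combining a Jacobian estimate with intersection theory.

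The paper is arranged as follows.

1. Section 2 gives the definitions and the main theorem.
2. Section 3 proves the theorem and derives a procedure that always terminates.
3. Section 4 shows, with two families of 2ODEs, that neither the exponent nor the exception can be removed.

## 2 The 1-form given by a nonlocal symmetry

Consider a rational 2ODE
$$z'=M(x,y,z)/N(x,y,z),\qquad z\equiv y',$$
with $M,N$ coprime polynomials. As in [1], a first integral $I$ belongs to $L_S$ if $dI=R\,\omega$, where $R$ is Liouvillian and $\omega=P_1dx+P_2dy+P_3dz$ has coprime polynomial coefficients. The form $\omega$ is read from the nonlocal symmetry, and $M/N=-(P_1+zP_2)/P_3$. It has a Darboux integrating factor [1, Theorem 3.2]. We call the symmetry *non-degenerate* if $P_3=N$.

**Definition 2.1.** Let $\omega$ be a 1-form on $\mathbb C^n$ with coprime polynomial coefficients. A polynomial $p$ is a **DP** of $\omega$ if it divides $\omega\wedge dp$. A function $R$ is a **Darboux integrating factor** if $R\omega$ is closed and $dR/R$ is rational. Write $dR/R=\sum\mathcal P_i\,dx_i/\Upsilon$ with coprime polynomials $\mathcal P_i$. This defines the function $\Upsilon$ of [1].

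**Definition 2.2.** The form $\omega$ is of **Riccati type** if
$$\omega=h\,\big(du-(c_2(t)u^2+c_1(t)u+c_0(t))\,dt\big),$$
where $h,t,u$ are algebraic functions on $\mathbb C^n$ and the $c_i$ are algebraic functions of one variable.

A form with an algebraic first integral is of Riccati type. A form that is not pulled back from a surface by algebraic functions is not.

**Theorem 2.1.** *Let $n\ge2$ and let the coefficients of $\omega$ have degree at most $d$. Suppose that $\omega$ has a Darboux integrating factor and is not of Riccati type. Then:*

*(a) $\omega$ has an integrating factor $R=\prod p_j^{\rho_j}$ with $\rho_j\in\mathbb Q$, unique up to a constant.*

*(b) $\omega$ has finitely many irreducible DPs, and their product has degree at most*
$$B(d)=5\cdot10^6\,(d+2)^3.$$

Part (a) follows from a known structure theorem. Part (b) is our result.

**Corollary 2.1.** *Let a rational 2ODE have a first integral in $L_S$, with a non-degenerate symmetry whose form is not of Riccati type. Put $d=\max(\deg M,1+\deg N)$ and take $R$ as in (a). If $\Upsilon$ is a polynomial, then $\deg\mathcal P_i<\deg\Upsilon\le B(d)$.*

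*Proof.* With $\mathfrak X=N\partial_x+zN\partial_y+M\partial_z$, we have [1, Corollary 2.1]
$$\mathfrak X(P_2)=P_2^2+(N_x+zN_y+M_z)P_2+MN_y-M_yN.$$
Comparing degrees gives $\deg P_2\le d-1$. Hence $P_1=-M-zP_2$ has degree at most $d$. Finally, $\Upsilon$ is the product of the $p_j$ with $\rho_j\ne0$. $\Box$

## 3 Bounding the Darboux polynomials

Throughout Sections 3.1–3.5, $\omega$ satisfies the hypotheses of Theorem 2.1.

We use the structure theorem of Cousin and Pereira [11] (see also [9, §2.3]). It says that a foliation of $\mathbb P^n$ with a Darboux integrating factor is either a rational pull-back of a Riccati foliation, or has an integrating factor $\prod p_j^{\rho_j}$ with rational exponents. Under our hypotheses the second case holds. The quotient of two such factors is an algebraic first integral, hence constant. This proves (a).

Put $\alpha=R\omega$. For the same reason, *if $f$ is algebraic and $f\alpha$ is closed, then $f$ is constant.*

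### 3.1 Closed forms associated with the integrating factor

Let $\Omega$ be the homogeneous form with coprime coefficients that defines the foliation on $\mathbb P^n$. Its coefficients have degree $e+1$, with $e\le d$. Put $\delta=e+2$ and write
$$\alpha=\Omega\prod_{j\in J}p_j^{\rho_j},\qquad\sum_{j\in J}\rho_jd_j=-\delta.\tag{1}$$
Here the $p_j$ are distinct irreducible homogeneous DPs, $d_j=\deg p_j$, and $\rho_j=0$ is allowed. It suffices to bound $\sum d_j$ for every such finite set $J$. Let $\Sigma_j=\{p_j=0\}$, and put
$$J_1=\{j:\rho_j\in\mathbb Z_{<0}\},\qquad J_0=J\setminus J_1,\qquad J_+=\{j:\rho_j>0\}.$$

Let $k$ be the least common denominator of the $\rho_j$. The field $K=\mathbb C(x_1,\dots,x_n)(R)$ is a cyclic extension of degree $k$. An *eigenfunction* (or *eigenform*) of character $\chi\in\mathbb Z/k$ is one that transforms like $R^\chi$ under the Galois group.

Let $\nu_j$ be the order along $\Sigma_j$, with $\nu_j(p_j)=1$. On eigenfunctions of character $\chi$ it takes values in $\chi\rho_j+\mathbb Z$. Call a homogeneous algebraic eigenfunction $f\neq0$ *regular* if its order along every hypersurface is non-negative. Then $f^k$ is a polynomial, so
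$$\sum_jd_j\,\nu_j(f)\le\deg f.\tag{2}$$

Take a smooth projective equivariant model $Y$ of $K$, lying over $\mathbb P^n$, on which the poles of $\alpha$ have normal crossings. Let $Y^\circ$ be their complement. By Deligne [12], $H^1(Y^\circ,\mathbb Q)$ has a functorial mixed Hodge structure with types $(1,0),(0,1),(1,1)$. Its subspace $F^1$ consists of the logarithmic 1-forms, which are closed. Kernels, images, preimages and intersections of substructures are substructures.

**Definition 3.1.** Let $H$ be the smallest mixed Hodge substructure whose complexification contains the class $[\alpha]$. Put $V=F^1H_{\mathbb C}$.

We have $H\ne0$, since otherwise $\alpha$ has a primitive in $K$. By minimality, $H$ is Galois stable and is killed by the $k$-th cyclotomic polynomial in a generator of the group. So the characters of $H_{\mathbb C}$ are exactly the units of $\mathbb Z/k$. Since $H_{\mathbb C}=V+\overline V$, *for each unit $\chi$ one of $\pm\chi$ occurs in $V$.*

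Fix a basis of eigenforms of $V$, containing $\alpha$ if $\alpha\in V$. Let $\beta_1,\dots,\beta_r$ be its members other than $\alpha$.

**Lemma 3.1.** *Let $t$ be a rational map from $Y$ onto a curve, with irreducible general fibre. Let $G\subset Y^\circ$ be a very general fibre and $H_G$ the image of $H$ in $H^1(G)$. If $V|_G\subset\mathbb C\,\alpha|_G$, then $H_G$ is nonzero of weight one, and $\alpha|_G$ is holomorphic on a smooth compactification of $G$.*

*Proof.* The space $F^1H_G=V|_G$ has dimension at most one. So $H_G$ is zero, or of rank one and type $(1,1)$, or of rank two and weight one. In the last case the conclusion holds.

In the first two cases $\alpha|_G=du$ or $\alpha|_G=c\,du/u$, with $u$ rational on $G$. The constant $c$ is a rational multiple of a residue of $\alpha$, and a very general fibre is a geometric generic fibre. Hence $\alpha=du+\varphi\,dt$ or $\alpha=c\,du/u+\varphi\,dt$, with $u,\varphi$ algebraic. Since $\alpha$ is closed, $\varphi$ is a function of $t$. Then $\omega$ is of Riccati type, a contradiction. $\Box$

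**Lemma 3.2.** *We have $r\ge1$. If $\alpha$ has a pole on $Y$, then $r\ge2$.*

*Proof.* Let $H'\subset H$ be a substructure with $\dim F^1H'=1$. Integrating a generator of $F^1H'$ gives a map to $\mathbb C^*$ or to an elliptic curve, and $H'$ vanishes on its fibres.

If $\dim V=1$, take $H'=H$. Then $H_G=0$, against Lemma 3.1. So $\dim V\ge2$.

It remains to exclude the case where $\dim V=2$, $\alpha\in V$ and $\alpha$ has a pole. Then $H$ is not of pure weight one. Take for $H'$ its weight one part if this is nonzero, and any rational line otherwise. By minimality $V=\mathbb C\alpha+F^1H'$. But $H_G$ is a quotient of $H/H'$, which has type $(1,1)$. This contradicts Lemma 3.1. $\Box$

Let $v$ be a general constant combination of the fields $\Omega_a\partial_b-\Omega_b\partial_a$. It satisfies $\alpha(v)=0$ and is tangent to every $\Sigma_j$. So it lowers no $\nu_j$, and it preserves regularity.

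Put $b_l=\beta_l(v)$. This is nonzero, since $\beta_l\wedge\alpha\ne0$. The form $\beta_l$ is logarithmic along the $\Sigma_j$ and holomorphic along all other hypersurfaces. Hence $b_l$ is regular of degree $e$. Writing $m_j(\beta_l)=\nu_j(b_l)$, we get from (2)
$$\sum_jd_j\,m_j(\beta_l)\le e.\tag{3}$$

### 3.2 Primitives near the zeros of $\alpha$

Let $\Pi\subset\mathbb P^n$ be a general plane. Then $\Omega|_\Pi$ has isolated zeros, and $C_j=\Sigma_j\cap\Pi$ is irreducible of degree $d_j$. Restriction to $\Pi$ preserves the orders along $\Sigma_j$ of the $\beta_l$ and of their wedge products in pairs.

Let $\pi:X\to\Pi$ be a reduction of singularities [13], chosen so that the exceptional curves and the strict transforms, still called $C_j$, have simple normal crossings. Each point of $X$ lies on finitely many invariant branches. The zero divisor $E$ of $\pi^*\Omega$ is effective and exceptional, and the divisor of $\alpha$ is
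$$\Delta=\pi^*\Big(\sum\rho_j\,(\Sigma_j\cap\Pi)\Big)+E=\sum_C\rho_C\,C.\tag{4}$$
Since $\alpha$ is closed, curves with $\rho_C\ne0$ are invariant. Let $Z$ be the union of those $C_j$ and those invariant exceptional curves for which $\rho_C>-1$.

**Lemma 3.3** (compare [9, §3.1]). *$Z$ meets no curve with $\rho_C\le-1$.*

*Proof.* Suppose that $\{x=0\}\subset Z$ crosses such a curve $\{y=0\}$. Substitute $(x^k,y^k)$ for $(x,y)$. The form becomes $\lambda\,dy/y+d(f/y^l)$, with $f$ holomorphic, and it has a pole along $y=0$.

It vanishes on $x=0$. So $\lambda=0$, and we may assume $f(0,y)=0$, $l\ge1$ and $y\nmid f$. The curves $f=cy^l$ then give infinitely many invariant branches through the origin, a contradiction. $\Box$

Let $\hat X\to X$ be an equivariant resolution of the cover defined by $K$. Let $\hat Z$ be the preimage of $Z$.

**Lemma 3.4.** *Each $\beta\in\{\beta_1,\dots,\beta_r\}$ has a holomorphic primitive $\xi_\beta$ near $\hat Z$ that vanishes on $\hat Z$. It is an eigenfunction with the character of $\beta$. If $\rho_j>-1$, then*
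$$0<\nu_j(\xi_\beta)\le m_j(\beta).\tag{5}$$

*Proof.* By Lemma 3.3, near a point of $Z$ the form $\alpha$ is
$$x^a\big(f\,dx/x+g\,dy\big)\quad\text{or}\quad x^ay^b\big(f\,dx/x+g\,dy/y\big),$$
with $a,b>0$ and $f,g$ holomorphic. So $\alpha$ is holomorphic near $\hat Z$ and vanishes on each component of $\hat Z$.

Let $\hat X^\circ$ be the complement of the poles of $\alpha$. Then $[\alpha]$ lies in the complexified kernel of $H^1(\hat X^\circ)\to H^1(\hat Z)$. By minimality, the pull-back of $H$ lies in this kernel.

Thus the logarithmic form $\beta$ has no residues on $\hat X^\circ$ and no periods on $\hat Z$. It has a primitive near $\hat Z$, which is locally constant on this compact curve. Normalized to vanish there, the primitive is unique, hence an eigenfunction.

As $\Pi$ is general, $\beta$ also vanishes on the hypersurfaces over $\Sigma_j$. Its local primitive $\xi$ vanishing there restricts to $\xi_\beta$, with the same order. Now $\beta(v)=v(\xi)$ gives (5). $\Box$

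### 3.3 Short relations among the characters

The order $k$ is not known to be bounded in terms of $d$. The next two lemmas make our estimates independent of it.

**Lemma 3.5.** *If $S$ contains at least $9/10$ of the units of $\mathbb Z/k$, then every $x\in\mathbb Z/k$ is a sum of at most five elements of $S$.*

*Proof.* Take $q\in\{4,5\}$, with $q\equiv x \pmod 2$ if $k$ is even. Choose uniformly a representation $x=u_1+\dots+u_q$ by units. The choices modulo the prime powers in $k$ are independent.

Modulo a power of $2$, each $u_i$ is uniform. Modulo an odd prime $p$, a class has $((p-1)^q+\epsilon)/p$ representations as a sum of $q$ units, with $|\epsilon|\le p-1$. The same holds with $q-1$ in place of $q$, and representations lift evenly to powers of $p$. So $u_i$ takes any given value with probability at most $1/\varphi(k)$ times
$$\prod_{p>2}\frac{1+(p-1)^{-2}}{1-(p-1)^{-3}}\le\frac{\exp(\pi^2/24)}{1-\zeta(3)/8}<2.$$
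The probability that some $u_i$ is outside $S$ is therefore less than $5\cdot2/10=1$. $\Box$

Put $s=126$, the largest integer with $\varphi(s)<40$. We define a family $\mathcal F$ of forms.

- If $k\le s$, let $\mathcal F=\{\beta_1\}$.
- If $k>s$, put in $\mathcal F$ one $\beta_l$ of character $\chi$ or $-\chi$ for each pair of units $\pm\chi\ne\pm1$.

Let $\bar m_j$ be the mean of $m_j$ on $\mathcal F$, and let $\mathcal F_j=\{\beta\in\mathcal F:m_j(\beta)\le20\bar m_j\}$. By (3), $\sum d_j\bar m_j\le e$.

For a family $\mathcal G$ of eigenforms with characters $\chi_\beta$, a *short relation* is a vector $\tau\in\mathbb Z^{\mathcal G}$ with $\sum\tau_\beta\chi_\beta=0$ and $\sum|\tau_\beta|\le s$.

**Lemma 3.6.** *If $\mathcal G\supset\mathcal F_j$, the short relations span $\mathbb Q^{\mathcal G}$.*

*Proof.* Let $\mathbf e_\beta$ be the basis vectors. If $k\le s$, each $k\mathbf e_\beta$ is a short relation.

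If $k>s$, the characters $\pm\chi_\beta$ with $\beta\in\mathcal F_j$ make up at least $(19/20)^2>9/10$ of the units. By Lemma 3.5, each $x\in\mathbb Z/k$ is represented by a vector $\tau^x$ of length at most five. The vectors $\tau^x+\mathbf e_\beta-\tau^{x+\chi_\beta}$ are short relations, and their sum over $x$ is $k\mathbf e_\beta$. $\Box$

**Proposition 3.1.** $\sum_{j\in J_0}d_j\le20se$.

*Proof.* Let $j\in J_0$. Then $m_j(\beta)>0$ for every $\beta\in\mathcal F$. For $\rho_j>-1$ this is (5). For $\rho_j\notin\mathbb Z$ it holds because $\chi_\beta$ is a unit, so that $m_j(\beta)\notin\mathbb Z$.

By Lemma 3.6, some short relation on $\mathcal F_j$ has $\sum\tau_\beta m_j(\beta)\ne0$. This number is the order of a rational function, so it is an integer. Hence $1\le20s\bar m_j$. Multiply by $d_j$ and sum. $\Box$

### 3.4 A Jacobian estimate

The order $\nu_j$ of a form means the least order of its coefficients.

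**Proposition 3.2.** *Either $\sum_{j\in J_1}d_j\le6e$, or, after renumbering $\beta_2,\dots,\beta_r$, we have $\beta_1\wedge\beta_2\ne0$ and the numbers $A_j=1+\nu_j(\beta_1\wedge\beta_2)$ satisfy*
$$\sum_{j\in J_+}d_jA_j\le(6+20s)\,e.\tag{6}$$

*Proof.* We may assume $J_1\ne\emptyset$, so $r\ge2$ by Lemma 3.2.

**First situation: $\beta_1\wedge\beta_l\wedge\Omega\ne0$ for some $l$.** Along $\Sigma_j$ the $\beta$'s are logarithmic, and $\Omega$ is $p_j$ times a logarithmic form. So the nonzero coefficients of this 3-form are regular. They have degree $e-1$ and order at least $\nu_j(\beta_1\wedge\beta_l)$. Now (2) and Proposition 3.1 give (6).

From here on these 3-forms all vanish. For $l\ge2$ write
$$\beta_l=g\beta_1+h\alpha,\qquad g=g_l=b_l/b_1.$$
Take local primitives $\xi$ of $\beta_1$ and $T$ of $\alpha$. Since $\beta_l$ is closed, $g$ and $h$ are functions of $(\xi,T)$, and $g_T=h_\xi$. The derivation $\partial=v/b_1$ acts on such functions as $\partial/\partial\xi$. Therefore
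$$\beta_1\wedge\beta_l=h\,\beta_1\wedge\alpha,\qquad dg\wedge d(\partial g)=(\partial g\,\partial^2h-\partial^2g\,\partial h)\,\beta_1\wedge\alpha.\tag{7}$$
The function $g$ is not constant, for otherwise $h$ would be constant too and the basis would be dependent. Also $\partial g\ne0$, since $g$ is not a first integral. So
$$Q_l=b_1v(b_l)-b_lv(b_1)=b_1^3\,\partial g$$
is nonzero and regular, of degree $3e$.

**Second situation: $dg\wedge d(\partial g)\ne0$ for some $l$.** Consider
$$\Theta=b_1^6\,dg\wedge d(\partial g)=(b_1db_l-b_ldb_1)\wedge(b_1dQ_l-3Q_ldb_1).$$
Put $m=\nu_j(b_1)$. Then $\nu_j(g)\ge-m$, and $\partial$ lowers $\nu_j$ by at most $m$. By (7),
$$\nu_j(\Theta)\ge6m-4m+\nu_j(\beta_1\wedge\beta_l)\ge\nu_j(\beta_1\wedge\beta_l).$$
The form $\Theta$ is logarithmic along the $\Sigma_j$ with $j\in J_0$ and has no other poles. So the nonzero coefficients of $\Theta\prod_{J_0}p_j$ are regular, of degree $6e-2+\sum_{J_0}d_j$. Their order along $\Sigma_j$ is at least $1+\nu_j(\beta_1\wedge\beta_l)$ for $j\in J_+$. Again (2) and Proposition 3.1 give (6).

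**Third situation: $dg\wedge d(\partial g)=0$ for every $l$.** Then $\gamma_l=dg_l/\partial g_l$ and $g_l\gamma_l$ are closed, and they are pulled back from the curve in the Stein factorization of $g_l$. The forms $\gamma_l-\beta_1$ and $g_l\gamma_l-\beta_l$ are closed multiples of $\alpha$, hence constant multiples. Write $\gamma_l=\beta_1+c_l\alpha$.

If all the $c_l$ are equal, the $g_l$ define the same fibration, and $V|_G\subset\mathbb C\,\alpha|_G$ on its fibres. By Lemma 3.1, $g_2$ is constant (possibly infinite) on each polar hypersurface of $\alpha$.

If $c_l\ne c_{l'}$, then $\alpha=(\gamma_l-\gamma_{l'})/(c_l-c_{l'})$. So $g_l$ or $g_{l'}$ is constant on each polar hypersurface.

If $g_l$ is constant on a hypersurface over $\Sigma_j$, then $\nu_j(Q_l)>0$, because $v$ is tangent to $\Sigma_j$. For $j\in J_1$ this order is an integer. Applying (2) to at most two of the $Q_l$ gives $\sum_{J_1}d_j\le6e$. $\Box$

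### 3.5 Bounding the exponents

We use two standard facts about a connected curve on a smooth surface [14, Ch. I, §2].

- Suppose an effective divisor with full support has intersection $\le0$ with every component and $<0$ with one. Then the intersection form is negative definite.
- On a negative definite curve, a $\mathbb Q$-divisor with intersection $\le0$ with every component is effective.

**Proposition 3.3.** *Suppose $\beta_1\wedge\beta_2\neq0$. For $i\in J_+$ put $y_i=m_i(\beta_1)+m_i(\beta_2)+20\bar m_i$. Then*
$$\rho_i\le\delta e\,(4sA_i+10s^2y_i).$$

*Proof.* Let $Z^\circ$ be the connected component of $Z$ that contains $C_i$, and write $\nu=\nu_i$. Put $\mathcal G=\mathcal F_i\cup\{\beta_1,\beta_2\}$ and $y=\max_{\mathcal G}\nu(\xi_\beta)$. By (5), $0<y\le y_i$.

Near a general point of $C_i=\{x=0\}$ take coordinates $(x,w)$. In this proof the order of a 2-form is measured against $dx/x\wedge dw$. Thus $\beta_1\wedge\beta_2$ has order $A_i$.

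*Step 1: two functions on $X$.* Each short relation $\tau$ on $\mathcal G$ gives a function $U_\tau=\prod\xi_\beta^{\tau_\beta}$, meromorphic near $Z^\circ$ in $X$. Its numerator and denominator are holomorphic eigenfunctions of order at most $sy$.

By Lemma 3.6, some $U=U_\tau$ has nonzero order. Inverting it if necessary, $\ell=\nu(U)$ is an integer with $1\le\ell\le sy$. Then $d\log U$ and $dw$ form a basis of the logarithmic 1-forms.

Each $d\log\xi_\beta$ is a constant combination of the $d\log U_\tau$. Comparing the $dw$ components, we find $U'=U_{\tau'}$ with
$$0\le a:=\nu(d\log U\wedge d\log U')\le\nu(d\log\xi_{\beta_1}\wedge d\log\xi_{\beta_2})\le A_i.$$
We may assume $\nu(U')\ge0$. Put $\kappa=a+\nu(U')+1$, so that $\kappa\le A_i+2sy$.

*Step 2: a count.* Consider the polynomials $f(U,U')$ of degree $<2\kappa$ in $U$ and $<2\ell$ in $U'$. They form a space of dimension $4\kappa\ell$. The derivation
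$$\frac{\partial f}{\partial U'}=\frac{dU\wedge df}{dU\wedge dU'}$$
lowers $\nu$ by at most $\kappa-1$. Applying it fewer than $2\ell$ times turns $f\ne0$ into a nonzero polynomial in $U$ alone. Hence
$$0\le\nu(f)\le(2\kappa-1)\ell+(2\ell-1)(\kappa-1)\le4\kappa\ell-3.$$
These orders are integers, so they take fewer values than the dimension. Therefore two polynomials $f_1,f_2$ have the same order and a quotient that is not constant on $C_i$.

Let $q,q'$ be the denominators of $U,U'$. For general $c$, the function
$$\Phi=(f_1-cf_2)\,q^{2\kappa}q'^{\,2\ell}$$
is a holomorphic eigenfunction. It vanishes on a curve not contained in $Z^\circ$ that meets $C_i$. Since $\ell+\nu(q)\le sy$,
$$\nu(\Phi)\le4\kappa sy+2s^2y^2\le y\,(4sA_i+10s^2y).\tag{8}$$

*Step 3: intersection numbers.* For a nonzero holomorphic eigenfunction $f$ near $Z^\circ$, write $\frac1k\operatorname{div}(f^k)=D(f)+\Gamma$. Here $D(f)$ is supported on $Z^\circ$, and $\Gamma$ has no component in $Z^\circ$.

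The divisor $\Gamma$ is effective. It is integral because, by Lemma 3.3, the cover is unramified near $Z^\circ$ outside $Z^\circ$. Hence $D(f)\cdot C=-\Gamma\cdot C\le0$ for $C\subset Z^\circ$, and $D(\Phi)\cdot C_i\le-1$. The divisor $D(\Phi\xi_{\beta_1})$ has full support, so $Z^\circ$ is negative definite.

Let $W$ be the $\mathbb Q$-divisor on $Z^\circ$ with $W\cdot C_i=-1$ and $W\cdot C=0$ for the other components. It is effective, and so is $D(\Phi)-W$. Thus the coefficient $w_i$ of $C_i$ in $W$ is at most $\nu(\Phi)$.

Choose $\beta\in\mathcal G$ with $\nu(\xi_\beta)=y$. The divisor $(w_i/y)D(\xi_\beta)-W$ does not contain $C_i$, and its intersection with each other component is $\le0$. So it is effective. By (3) and (5),
$$\deg\pi_*W\le(w_i/y)\,e.\tag{9}$$

By Lemma 3.3, $\Delta\cdot W=-\rho_i$. Every exceptional curve has intersection $\ge0$ with $W$, so $E\cdot W\ge0$. From (1) and (4) we get
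$$\rho_i=\delta\deg\pi_*W-E\cdot W\le\delta\deg\pi_*W.$$
Together with (8) and (9), this gives the claim. $\Box$

*Proof of Theorem 2.1(b).* Proposition 3.1 bounds the sum over $J_0$. In the first alternative of Proposition 3.2 we are done.

In the second, (3) gives $\sum d_iy_i\le22e$. By (6) and Proposition 3.3,
$$\sum_{i\in J_+}d_i\rho_i\le\delta e^2(24s+300s^2).$$
By (1), $\sum_{J_1}d_j\le\delta+\sum_{J_+}d_i\rho_i$. With $s=126$,
$$\sum_{j\in J}d_j\le2520\,e+\delta+4\,765\,824\,\delta e^2\le5\cdot10^6\,\delta^3.\qquad\Box$$

**Remark 3.1.** If $R$ is rational, the constant drops to $28$. Indeed $k=1$, so $\sum_{J_0}d_j\le e$ and $\sum d_jA_j\le7e$. We can take $U=\xi_{\beta_1}$ and $U'=\xi_{\beta_2}$, which gives $\kappa\le A_i$ and $w_i\le4A_i\ell$. Using $\beta=\beta_1$ in (9), we obtain $\rho_i\le4\delta eA_i$, and so $\sum d_j\le28(d+2)^3$.

### 3.6 Constructing a procedure that terminates

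We combine the bound with the extactic determinant [15, 3]. Let $\omega$ be the form of a nonlocal symmetry of a 2ODE. Let $\mathfrak X_1,\mathfrak X_2,\mathfrak X_3$ be the fields $P_a\partial_b-P_b\partial_a$, $a<b$.

**Procedure *BDIF*:**

1. Start from the row of all monomials of degree at most $B(d)$. Apply the $\mathfrak X_i$ repeatedly, keeping each row that raises the rank over $\mathbb C(x,y,z)$.
2. If the rank is not full, answer "rational first integral" and stop.
3. Factor the determinant of the rows kept. Retain the irreducible factors $p_j$ that are DPs.
4. Solve the linear system $\sum_j\rho_j\,\mathfrak X_i(p_j)/p_j=-\operatorname{div}\mathfrak X_i$, $i=1,2,3$.
5. If there is a solution, return $R=\prod p_j^{\rho_j}$. Otherwise answer "Riccati type, or no Darboux integrating factor".

**Corollary 3.1.** *The procedure is deterministic and correct. It uses a number of field operations polynomial in $d$, and one factorization of a polynomial whose degree is polynomial in $d$.*

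*Proof.* The span of the rows is stable under the $\mathfrak X_i$, and so is its annihilator. The entries of a reduced echelon basis of the annihilator are therefore killed by the $\mathfrak X_i$. They cannot all be constant, because the monomials are independent. This justifies step 2.

If $p$ is a DP of degree at most $B(d)$, a constant combination of the columns consists of iterated derivatives of $p$. These are multiples of $p$, so $p$ divides the determinant. Theorem 2.1 now justifies step 5. All sizes and degrees are polynomial in $d$. $\Box$

## 4 Optimality of the bound

### 4.1 Some extreme 2ODEs

**Theorem 4.1.** *For each $a\ge2$ there is a rational 2ODE with a non-degenerate symmetry such that:*

- *its form $\omega$ has degree at most $3a+1$ and is not of Riccati type;*
- *$\omega$ has a rational integrating factor, for which $\Upsilon$ is a polynomial with an irreducible factor of degree greater than $a^3$.*

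*Proof.* Put $L=a(a+1)$, $m=aL$, $\lambda=\sqrt2$, $\mu=\sqrt3$, and
$$q_1=y+x^a,\qquad q_2=y+x^{a+1},\qquad f_1=q_1/y,\qquad f_2=q_2/y.$$
Let $T$ be the Taylor expansion of $f_1^\lambda f_2^\mu$ in $x$, truncated modulo $x^m$. Its monomials are $x^wy^{-l}$ with $w<m$ and $w/(a+1)\le l\le w/a$. So
$$q_3=y^LT+x^mz$$
is a polynomial, and $m+1\le\deg q_3<L+a^3=m+a$. It is irreducible, since it is linear in $z$ and $y^LT\equiv y^L \pmod x$.

Put $f_3=q_3/y^L$ and
$$I=\log f_3-\lambda\log f_1-\mu\log f_2,\qquad\omega=x^{1-m}\,y\,q_1q_2q_3\,dI.$$
The function $I$ vanishes to order exactly $m$ along $x=0$. Hence $\omega$ is polynomial, of degree at most $3a+1$, and $P_3=xyq_1q_2$.

Along each factor $p$ of $P_3$, the form $\omega$ is a nonzero multiple of $dp$, and $p_x+zp_y\not\equiv0\pmod p$. So $P_3$ and $P_1+zP_2$ are coprime. The 2ODE $z'=-(P_1+zP_2)/P_3$ therefore has a non-degenerate symmetry, and $R=x^{m-1}/(yq_1q_2q_3)$.

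The $dz$ component of $xyq_1q_2q_3\,dR/R$ is $-x^{m+1}yq_1q_2$. None of its factors divides the whole form, so $\Upsilon=xyq_1q_2q_3$.

If $\omega$ were of Riccati type, $dI$ would vanish on an algebraic curve through a general point. Since $1,\lambda,\mu$ are independent over $\mathbb Q$, taking residues shows that $f_1,f_2,f_3$ are constant on that curve. This is impossible, because $(f_1,f_2,f_3)$ is a birational map. $\Box$

The second family uses orthogonal polynomials, an idea that goes back to the planar examples [7, 8].

**Theorem 4.2.** *For $m\ge1$, the quadratic 2ODE*
$$z'=(y+z)^2+x(y+z)+m-z$$
*has a non-degenerate symmetry and a non-elementary first integral in $L_S$. The Darboux integrating factor of its form is unique up to a constant, and $\Upsilon$ is an irreducible polynomial of degree $m+1$.*

*Proof.* Put $u=y+z$ and $\omega=du-(u^2+xu+m)\,dx$, so that $P_3=N=1$. Let $h(x)$ be the Hermite polynomial of degree $m$. It has simple roots and satisfies $h''-xh'+mh=0$.

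The polynomial $p=hu+h'$ is irreducible, and along solutions $dp/dx=(u+x)p$. It follows that $dI=R\omega$ for
$$R=\frac{e^{x^2/2}}{p^2},\qquad I=-\frac{e^{x^2/2}}{hp}-\int\frac{e^{x^2/2}}{h^2}\,dx.$$
The coefficients of $p\,dR/R=xp\,dx-2\,dp$ are coprime, so $\Upsilon=p$.

Suppose the integral were elementary. By Liouville's theorem [16] it would equal $w\,e^{x^2/2}$ plus a constant, with $w$ rational. Then $hw\,e^{x^2/2}$ would solve Hermite's equation and so be entire. Thus $q=hw$ would be a nonzero polynomial with $q''+xq'+(m+1)q=0$, which the leading coefficient rules out. So $I$ is not elementary.

Let $\tilde R$ be a Darboux integrating factor not proportional to $R$. Then $d\log(\tilde R/R)=R_0\,\omega$, where $R_0$ is a rational integrating factor. So $R_0/R=f(x,u)\,e^{-x^2/2}$ is a first integral, with $f$ rational and depending on $u$. A general solution $u(x)$ is then algebraic over $\mathbb C(x,e^{x^2/2})$. As $I$ is constant on it, the integral is elementary, a contradiction. $\Box$

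### 4.2 Final observations

1. Corollary 2.1 and Theorems 4.1 and 4.2 answer Question 1 of [1]. Outside the Riccati type, the largest possible degree of $\Upsilon$ grows like $d^3$. Inside it, the degree is unbounded already for $d=2$.

2. By Theorem 2.1(a), a form with a Darboux integrating factor but no algebraic one is of Riccati type. For such forms the bounds of [9], which use the singularities, remain the available tool.

3. Theorem 4.1 shows optimality for the DPs and for the algebraic integrating factor, which is the one prescribed in [1] for elementary first integrals. In that example the transcendental factor $Re^I$ does not involve $q_3$. We do not know the optimal exponent for the *smallest* Darboux integrating factor.

4. For degenerate symmetries, studied in [17], and for ODEs of higher order, Theorem 2.1 applies with $d$ the degree of $\omega$.

5. We have not optimized the constant. Procedure *BDIF* establishes termination and polynomial complexity, and is not proposed as a practical method.
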